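\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{re}[thm]{Remark}

\newenvironment{pf}{\noindent {\it Proof.}}{\hfill$\Box$\medskip}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Mod $p$ Homotopy Types of Projective Manifolds]{On the Mod $p$ Homotopy Types of\\ Simply Connected Projective Manifolds}
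\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for each odd prime $p$, cup products and Steenrod operations in the mod $p$ cohomology of a smooth complex projective variety obey a dimension inequality which fails for almost complex manifolds.
The proof combines motivic Steenrod operations with $p$-adic nearby cycles, and makes no assumption on the reduction of the variety.
We give two applications.
First, there are arbitrarily highly connected spaces with finite homotopy groups whose even-dimensional complex bordism is not generated by smooth projective varieties.
Second, in every sufficiently large even dimension there is a simply connected almost complex manifold which has the homotopy type of complex projective space away from $p$, but receives no continuous map of degree prime to $p$ from a smooth projective variety.
\end{abstract}

\maketitle

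\section{Introduction}

\subsection{Background and motivation}
Let $T$ be a topological space.
A smooth complex projective variety $X$ of dimension $n$, together with a continuous map $X(\CC)\to T$, defines an element of the complex bordism group $MU_{2n}(T)$.
Call an integral combination of such elements {\em algebraic}.
By a theorem of Milnor, every class is algebraic when $T$ is a point (see \cite{Stong}).
The same is then true of $\CC\PP^\infty$ and $BU$.

This agreement between algebraic and complex cobordism goes a long way.
The Levine--Morel cobordism ring of $\CC$ is $MU_*$ \cite{LM}.
Gepner and Snaith \cite{GS} showed that periodic algebraic cobordism is obtained from $BGL$ by inverting a Bott element, just as periodic complex cobordism is obtained from $BU$, and that passage to complex points carries the one description to the other.
It is natural to ask where the agreement stops, that is, which topological properties distinguish projective manifolds from stably complex ones.

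Rationally, Hodge theory supplies many such properties, for instance formality \cite{DGMS} and Voisin's restrictions on the cohomology ring \cite{Voisin}.
Harmonic maps supply others when the fundamental group is infinite; Carlson and Toledo \cite{CT} used them to find manifolds which are not dominated by K\"ahler manifolds.
None of this applies to a simply connected space $T$ with finite homotopy groups.
The classical torsion obstructions of Atiyah--Hirzebruch \cite{AH} and Totaro \cite{Totaro} do not apply either, because they come from complex cobordism itself.
One might therefore expect every element of $MU_{2n}(T)$ to be algebraic for such a space.

We show that this is false, by proving a new restriction on projective manifolds.
Let $p$ be an odd prime, and take cohomology with coefficients in $\FF_p$.
Write $\beta=Q_0,Q_1,Q_2,\ldots$ for the Milnor operations.
Say that a class $x$ of degree $d$ has {\em large rank} if there are classes $u_1,\ldots,u_r$ of degree $a$ and $u'_1,\ldots,u'_r$ of degree $d-a$, with $0<a<d$ and $r>\binom{d}{a}$, such that
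$$
u_iu'_j\equiv\delta_{ij}x
$$
modulo the ideal generated by the image of $\beta$.
Put
$$
\eta(x):=Q_0Q_1\cdots Q_{d-1}x.
$$
Our main result, Theorem \ref{main}, says that {\em if $x_1,\ldots,x_N$ are classes of large rank on a smooth complex projective variety $X$, and the product $\eta=\eta(x_1)\cdots\eta(x_N)$ is nonzero, then}
$$
\dim_\CC X\ \geq\ \tfrac{1}{2}\deg\eta+\lfloor N/p^2\rfloor.
$$
On stably complex manifolds, by contrast, such products can be nonzero within a bounded distance of the top degree, however large $N$ is.

It follows that non-algebraic bordism classes exist on spaces of arbitrarily high connectivity whose homotopy groups are finite $p$-groups (Theorem \ref{steenrod}).
It also follows that a simply connected projective manifold of large dimension can be altered at the single prime $p$ so that it remains almost complex, but is no longer the target of a map of degree prime to $p$ from any projective manifold (Corollary \ref{exotic}).
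We know of no earlier torsion obstruction of this kind for simply connected spaces.

The method has several sources.
Bloch and Esnault \cite{BE} were the first to bound the coniveau of mod $p$ classes on complex varieties by means of the $p$-adic nearby cycles of Bloch and Kato \cite{BK}, and Farb, Kisin and Wolfson \cite{FKW} gave a prismatic version of their argument.
These works concern particular varieties with good reduction.
To treat all varieties we pass to the limit over all models, as in \cite{Fujiwara}.
The idea of transporting motivic Steenrod operations along nearby cycles over an infinitely ramified base appears in work of Annala--Elmanto \cite{AE} and Carmeli--Feng \cite{CF}.
Our calculation with symbols is an elementary form of Kurihara's exponential map \cite{Kurihara}, and the definition of large rank is modeled on Bogomolov's unramified classes \cite{Bogomolov}.

\subsection{Organization of the paper}
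In Section 2 we put a multiplicative weight filtration on the mod $p$ cohomology of a smooth projective variety.
The Milnor operations shift it as they shift motivic weight, and the top class has weight at least the dimension.
Its advantage over motivic weight is that a class drops in weight as soon as it vanishes on certain henselian valued fields, even if it is nonzero at the generic point.

Section 3 studies these fields.
We do not show that a class of large rank vanishes on them, only that it does so after multiplication by a suitable class on a supersingular elliptic curve $E$.
In Section 4 we deduce the inequality by counting weights on $X\times E^N$.

Section 5 is purely topological.
We construct highly connected spaces carrying a class $x$ of large rank with $\eta(x)\neq 0$, and then use manifolds with singularities to produce bordism classes on their powers.
The applications are given in Section 6.

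\section{A Weight Filtration}

\subsection{Conventions}
Throughout, $p$ is an odd prime, cohomology has coefficients in $\FF_p$ unless otherwise indicated, and varieties are connected.
We identify the \'etale and singular cohomology of complex varieties.

Choose an isomorphism of fields $\CC\cong\overline{\QQ}_p$.
It gives a valuation $v$ on $\CC$ with $v(p)=1$.
The valuation ring $\OO\subset\CC$ is strictly henselian, its residue field $k$ is algebraically closed of characteristic $p$, and $\OO[1/p]=\CC$.

\begin{defn}
A {\em test field} is the fraction field $K$ of a strictly henselian valuation ring $V$ which dominates $\OO$.
A class in the cohomology of a complex variety $Y$ is {\em locally zero} if it vanishes in $H^*(K)$ for every test field $K$ and every $\CC$-morphism $\spec K\to Y$.
\end{defn}

We need the following results of Rost and Voevodsky.
For a smooth $\CC$-scheme $U$, let $C(U)$ be the singular cochains on $U(\CC)$ and let $C_w(U)$ be the complex computing mod $p$ motivic cohomology in weight $w\geq 0$.
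Regard both as presheaves of spectra, indexed cohomologically.
Passage to complex points gives multiplicative maps $C_w\to C$.
\begin{enumerate}
\item[(V1)]
On a local ring of a smooth $\CC$-scheme, $C_w\to C$ identifies $C_w$ with the truncation $\tau^{\leq w}C$.
For any field $K\supset\CC$, the norm residue map $K^M_*(K)/p\to H^*(K)$ is an isomorphism \cite{V11}.
\item[(V2)]
The operation $Q_j$ lifts to a stable motivic operation of bidegree $(2p^j-1,p^j-1)$; see \cite{V03} and \cite[\S 3.4]{V10}.
In particular there is a map of presheaves of spectra $C_w\to C_{w+p^j-1}[2p^j-1]$ which covers $Q_j:C\to C[2p^j-1]$ up to homotopy.
\end{enumerate}

\subsection{The limit of the special fibers}
Let $Y$ be a smooth projective variety of dimension $n$.
A {\em model} of $Y$ is an integral projective $\OO$-scheme $\Y$ with generic fiber $Y$.
The models form a cofiltered system, and each special fiber $\Y_k$ has dimension $n$.
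Let
$$
\fY:=\lim_{\Y}\,(\Y_k)_{\text{\'et}}
$$
be the limit of their \'etale topoi.
By \cite[VI, \S\S 8--9]{SGA4}, this is a coherent topos, it has enough points, and its cohomology is the colimit of the cohomology of the $\Y_k$.
A projective $k$-scheme of dimension $n$ has $p$-cohomological dimension at most $n$ \cite[X, 5.2]{SGA4}.
Hence $\fY$ has $p$-cohomological dimension at most $n$.

A point of $\fY$ is a compatible system $\bar y$ of geometric points of the $\Y_k$.
Write $y$ for the underlying system of points, and set
$$
A:=\colim_\Y\OO_{\Y,y},\qquad B:=\colim_\Y\OO^{sh}_{\Y,\bar y}.
$$
Then $A$ is a local subring of $\CC(Y)$ and $B$ is its strict henselization.
The following lemma is standard (cf.\ \cite{Fujiwara}).

\begin{lem}\label{stalk}
The ring $B[1/p]$ is a henselian local ring whose residue field is a test field.
\end{lem}

\begin{pf}
A finitely generated ideal of $A$ containing $p^m$ comes from an ideal sheaf of finite type, containing $p^m$, on some model.
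Its blow-up is again a model, so the ideal is principal.

Let $J:=\bigcap_m p^mA$.
If $f\notin p^mA$, then the principal ideal $(f,p^m)$ of the local ring $A$ must be generated by $f$.
Thus the elements outside $J$ are exactly the divisors of powers of $p$, and of any two such elements one divides the other.
It follows that $A/J$ is a valuation ring with fraction field $(A/J)[1/p]$.
Its strict henselization $V=B/JB$ is a valuation ring with the same value group, so $K=V[1/p]$ is a test field.

Since $J=pJ$ and $B$ has no $p$-torsion, $JB$ is also an ideal of $B[1/p]$, with quotient $K$.
The pair $(B,JB)$ is henselian, and this property depends only on the nonunital ring $JB$ \cite{Gabber}.
Therefore $(B[1/p],JB)$ is a henselian pair whose quotient is a field.
\end{pf}

Let $F$ be one of the presheaves $C$ or $C_w$.
For each model, sheafify the presheaf $U\mapsto F(U_\CC)$ on the \'etale site of $\Y$, restrict it to $\Y_k$, and pull it back to $\fY$.
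Let $\Psi F$ be the colimit of these sheaves over all models.
This construction is natural for maps of presheaves of spectra and is compatible with products.
All the sheaves involved lie in nonnegative cohomological degrees, so equivalences between them are detected on stalks.

\begin{prop}\label{psi}
There is a canonical isomorphism $H^*(Y)\cong H^*(\fY,\Psi C)$.
The stalk of $\Psi C$ at $\bar y$ has cohomology $H^*(K)$, where $K$ is the field of Lemma \ref{stalk}.
The map $\Psi C_w\to\Psi C$ identifies $\Psi C_w$ with $\tau^{\leq w}\Psi C$.
\end{prop}

\begin{pf}
On a model, $C$ gives the complex $Rj_*\FF_p$, where $j:Y\to\Y$ is the inclusion.
By proper base change over $\OO$, its restriction to $\Y_k$ has cohomology $H^*(Y)$.
The first claim follows by passing to the colimit.
The stalk of $\Psi F$ at $\bar y$ is the value of $F$, extended by continuity, on $B[1/p]$.
This ring is a filtered colimit of local rings of smooth $\CC$-schemes, so the other claims follow from Lemma \ref{stalk} and (V1).
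\end{pf}

\subsection{The filtration}

\begin{defn}
The classes of {\em weight at most $w$} on $Y$ are the elements of
$$
W_wH^i(Y):=\im\{H^i(\fY,\tau^{\leq w}\Psi C)\lra H^i(Y)\}.
$$
\end{defn}

\begin{prop}\label{weights}
Let $Y$ be a smooth projective variety of dimension $n$.
\begin{enumerate}
\item $W_w\cdot W_{w'}\subset W_{w+w'}$.
\item $W_iH^i(Y)=H^i(Y)$, and a locally zero class of degree $i$ lies in $W_{i-1}$.
\item $Q_jW_w\subset W_{w+p^j-1}$.
\item $W_wH^{2n}(Y)=0$ for $w<n$.
\end{enumerate}
\end{prop}

\begin{pf}
By Proposition \ref{psi}, $W_w$ is the image of $H^*(\fY,\Psi C_w)$.
This gives (1), and together with (V2) it gives (3).
A class of degree $i$ always lifts to $\tau^{\leq i}\Psi C$.
It lifts further to $\tau^{\leq i-1}\Psi C$ if the section of $\mathscr{H}^i(\Psi C)$ which it defines is zero, and this can be checked on stalks.
This proves (2).
Finally, $H^i(\fY,\tau^{\leq w}\Psi C)=0$ for $i>n+w$ by the bound on cohomological dimension, which proves (4).
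\end{pf}

\section{Symbols over Test Fields}

In this section $K$ is a test field with valuation ring $V$.
We identify $H^*(K)$ with $K^M_*(K)/p$ and write its elements as sums of symbols $\{f_1,\ldots,f_d\}$.
Since $p$ is odd, $\{-1\}=0$ and symbols are alternating.
Since $K$ contains all roots of unity, symbols lift to $\ZZ/p^2$-coefficients, so $\beta$ vanishes on $H^*(K)$.

\subsection{Principal units}
For a positive rational number $t$, let $U(t):=1+p^tV$.
The following is familiar from \cite{BK}.

\begin{lem}\label{units}
If $f_i\in U(t_i)$ and $t_1+\cdots+t_m\geq p/(p-1)$, then $\{f_1,\ldots,f_m\}=0$.
\end{lem}

\begin{pf}
Suppose first that $m=1$, and choose $\lambda\in\OO$ with $\lambda^{p-1}=p$.
The monic polynomial $((1+\lambda z)^p-1)/\lambda^p$ reduces to $z^p+z$, so it takes every value in the strictly henselian ring $V$.
Hence $f_1$ is a $p$-th power.

Now let $a$ and $b$ be nonzero elements of the maximal ideal, and put $u=1+ab/(1-a)$.
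Then $1-a(1-b)=(1-a)u$, and the Steinberg relation gives
$$
\{1-a,1-b\}=-\{u,a(1-b)\}.
$$
Thus $\{U(s),U(t)\}\subset\{U(s+t),K^\times\}$, and the lemma follows by induction.
\end{pf}

\subsection{Logarithmic forms}
Let $\Omega$ be the quotient of the $V$-module $(V/p)\otimes_\ZZ K^\times$, in which we write $\dlog f$ for $1\otimes f$, by the relations
$$
f\dlog f+(1-f)\dlog(1-f)=0,\qquad f\in V-\{0,1\}.
$$
Let $\Omega^d$ be its $d$-th exterior power over $V$.

\begin{prop}\label{exp}
For $d\geq 1$ there are additive maps
\begin{align*}
\dlog&:H^d(K)\lra\Omega^d, & \{f_1,\ldots,f_d\}&\mapsto\dlog f_1\land\cdots\land\dlog f_d,\\
\exp&:\Omega^d\lra H^{d+1}(K), & a\dlog f_1\land\cdots\land\dlog f_d&\mapsto\{1+pa,f_1,\ldots,f_d\}.
\end{align*}
In particular, if $\dlog x=0$, then $\{f\}\cdot x=0$ for all $f\in U(1)$.
\end{prop}

\begin{pf}
For the first map we must check that $\omega=\dlog f\land\dlog(1-f)$ vanishes.
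If $f\in V$, the defining relation gives $f\omega=0$ and $(1-f)\omega=0$, so $\omega=0$.
Otherwise $g=1/f$ lies in $V$, and $\omega=-\dlog g\land\dlog(1-g)=0$.

For the second map, Lemma \ref{units} shows that $\{U(2)\}=0$.
Hence $a\mapsto\{1+pa\}$ is a homomorphism $V/p\to H^1(K)$, and $\exp$ is well defined on $(V/p)\otimes\Lambda^d_\ZZ K^\times$.
It remains to check the defining relations.
For nonzero $a,f\in V$, the Steinberg relation $\{1+paf,-paf\}=0$ gives $\{1+paf,f\}=-\{1+paf,-pa\}$.
Adding this to the same identity for $1-f$, we obtain
$$
\{1+paf,f\}+\{1+pa(1-f),1-f\}=-\{1+pa,-pa\}=0.
$$
The last assertion holds because $\{1+pa\}\cdot x=\exp(a\dlog x)$.
\end{pf}

\begin{lem}\label{rank}
Let $M$ be a $V$-module and let $r>\binom{d}{a}$.
Suppose that $\omega\in\Lambda^dM$, $\omega_i\in\Lambda^aM$ and $\omega'_j\in\Lambda^{d-a}M$ satisfy $\omega_i\land\omega'_j=\delta_{ij}\omega$ for $1\leq i,j\leq r$.
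Then $\omega=0$.
\end{lem}

\begin{pf}
Exterior powers commute with filtered colimits, so we may assume that $M$ is finitely presented.
As $V$ is a valuation ring, $M$ is then a finite sum of cyclic modules $V/I_s$ \cite{Warfield}.
Hence $\Lambda^dM=\bigoplus_S V/I_S$, where $S$ runs over sets of $d$ indices and $I_S=\sum_{s\in S}I_s$.
The projection to the summand indexed by $S$ is induced by the map $M\to(V/I_S)^S$.
We may therefore assume that $M=(V/I)^d$.

Lift the $\omega_i$ to $\Lambda^a(V^d)$, which is free of rank less than $r$.
They are linearly dependent over $K$.
After scaling, we obtain a relation $\sum_i c_i\omega_i=0$ with all $c_i\in V$ and $c_j=1$ for some $j$.
Multiplying by $\omega'_j$ gives $\omega=0$.
\end{pf}

\subsection{An auxiliary elliptic curve}

\begin{prop}\label{curve}
There are a complex elliptic curve $E$ and classes $c,c'\in H^1(E)$, with $cc'\neq 0$, such that at every point of $E$ with values in a test field
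$$
c\in\{U(1)\}\qquad\text{and}\qquad c'\in\{U(\tfrac{1}{p(p-1)})\}.
$$
\end{prop}

\begin{pf}
We first recall the group schemes of order $p$ over $\OO$.
By \cite{TO}, such a group scheme $H$ is determined by its {\em degree}, the number $\deg H\in[0,1]$ for which its cotangent module at the identity is $\OO/p^{\deg H}$.
Its Cartier dual $H^\vee$ has degree $1-\deg H$.
For $\mu\in\OO$ with $v(\mu)\leq 1/(p-1)$, let $\G_\mu=\spec\OO[z,1/(1+\mu z)]$ be the smooth group scheme for which $1+\mu z$ is a character.
The map $z\mapsto((1+\mu z)^p-1)/\mu^p$ is an isogeny $\G_\mu\to\G_{\mu^p}$ whose kernel has order $p$ and degree $1-(p-1)v(\mu)$ \cite{SOS}.
This kernel is therefore $H^\vee$ if $v(\mu)=\deg H/(p-1)$.
Torsors under the smooth group $\G_\mu$ over a strictly henselian ring $V$ are trivial, so every $H^\vee$-torsor over $V$ is a fiber of the isogeny.
Its Kummer class over $K$ is thus represented by an element of
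$$
1+\mu^pV=U(\tfrac{p}{p-1}\deg H).
$$

Now let $\E$ be an elliptic curve over $\OO$ whose Hasse invariant has valuation $1/p$.
For instance, take a Legendre curve whose parameter makes the Hasse polynomial equal to $p^{1/p}$.
The Newton polygon of multiplication by $p$ on its formal group has vertices $(1,1)$, $(p,1/p)$ and $(p^2,0)$ (cf.\ \cite[\S 3.10]{Katz}).
There are thus $p-1$ points of order $p$ with valuation $1/p$, which together with the origin form a subgroup, and the remaining ones have valuation $1/(p^2(p-1))$.
The degree of a subgroup scheme of order $p$ is the sum of the valuations of its nonzero points.
Hence $\E$ has subgroup schemes $H$ and $H'$ of order $p$, of degrees $(p-1)/p$ and $1/p^2$.

The dual isogenies $\E/H\to\E$ and $\E/H'\to\E$ are torsors under $H^\vee$ and $H'^\vee$.
Let $c$ and $c'$ be their classes on the generic fiber $E$.
These are distinct connected coverings, so $c$ and $c'$ form a basis of $H^1(E)$ and $cc'\neq 0$.
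Every $K$-point of $E$ extends to a $V$-point of $\E$, and the first paragraph gives the result.
\end{pf}

\section{The Dimension Inequality}

\subsection{Classes of large rank}

\begin{defn}\label{large}
Let $T$ be a space.
A class $x\in H^d(T)$ has {\em large rank} if there are integers $0<a<d$ and $r>\binom{d}{a}$, and classes $u_1,\ldots,u_r\in H^a(T)$ and $u'_1,\ldots,u'_r\in H^{d-a}(T)$, such that every $u_iu'_j-\delta_{ij}x$ lies in the ideal generated by $\beta H^*(T)$.
\end{defn}

This property is preserved by pullback along continuous maps.
For any $x\in H^d(T)$, the class $\eta(x)=Q_0\cdots Q_{d-1}x$ has degree $2w(d)$, where
$$
w(d):=1+p+\cdots+p^{d-1}.
$$

\begin{prop}\label{drop}
Let $Y$ be a smooth projective variety with morphisms $\pi_1,\ldots,\pi_N:Y\to E$, and put $c_i=\pi_i^*c$ and $c'_i=\pi_i^*c'$.
\begin{enumerate}
\item If $x\in H^d(Y)$ has large rank, then $\eta(x)c_i$ has weight at most $w(d)$.
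\item The product $c'_1\cdots c'_N$ has weight at most $N-\lfloor N/p^2\rfloor$.
\end{enumerate}
\end{prop}

\begin{pf}
Restrict to a test field $K$.
Since $\beta$ vanishes on $H^*(K)$, the relations of Definition \ref{large} become equalities there.
The map $\dlog$ is multiplicative, so $\dlog x=0$ by Lemma \ref{rank}.
Propositions \ref{exp} and \ref{curve} now show that $xc_i$ vanishes in $H^{d+1}(K)$.
Thus $xc_i$ is locally zero, and it has weight at most $d$ by Proposition \ref{weights}(2).
The $Q_j$ are derivations which vanish on $H^*(E)$, so
$$
\eta(x)c_i=Q_0\cdots Q_{d-1}(xc_i).
$$
By Proposition \ref{weights}(3), this has weight at most $d+\sum_{j<d}(p^j-1)=w(d)$.

By Lemma \ref{units} and Proposition \ref{curve}, a product of $p^2$ of the $c'_i$ is locally zero, so it has weight at most $p^2-1$.
Grouping the factors gives (2).
\end{pf}

\subsection{Counting weights}

\begin{thm}\label{main}
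Let $X$ be a smooth complex projective variety and let $x_1,\ldots,x_N\in H^*(X)$ be classes of large rank.
If $\eta=\eta(x_1)\cdots\eta(x_N)$ is nonzero, then
$$
\dim_\CC X\ \geq\ \tfrac{1}{2}\deg\eta+\lfloor N/p^2\rfloor.
$$
\end{thm}

\begin{pf}
Write $n=\dim X$ and $2w=\deg\eta$.
By Poincar\'e duality there is a class $z\in H^{2n-2w}(X)$ with $z\eta\neq 0$.
On $Y=X\times E^N$, the class
$$
z\cdot(\eta(x_1)c_1)\cdots(\eta(x_N)c_N)\cdot(c'_1\cdots c'_N)
$$
is then a nonzero element of the top cohomology group.
By Propositions \ref{weights} and \ref{drop}, it has weight at most
$$
(2n-2w)+w+(N-\lfloor N/p^2\rfloor).
$$
By Proposition \ref{weights}(4), this number is at least $\dim Y=n+N$.
\end{pf}

\begin{re}
The filtration depends on the chosen valuation of $\CC$, but the theorem involves only $H^*(X)$ as an algebra over the Steenrod algebra.
It extends to Moishezon manifolds, since they receive maps of degree one from projective manifolds.
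The proof does not apply to compact K\"ahler manifolds, and we do not know whether the inequality holds for them.
\end{re}

\section{Classes of Large Rank in Topology}

\subsection{A class of degree two}

\begin{prop}\label{two}
For every $r\geq 2$ there is a space $S_r$ with classes $x_i,x'_j,s_{ij}\in H^1(S_r)$, for $1\leq i,j\leq r$, and $\alpha\in H^2(S_r)$, such that
$$
x_ix'_j=\delta_{ij}\alpha+\beta s_{ij}\qquad\text{and}\qquad Q_0Q_1\alpha\neq 0.
$$
\end{prop}

\begin{pf}
Let $G=(\ZZ/p)^{2r}$, so that $H^*(BG)$ is the tensor product of an exterior algebra on classes $x_i,x'_i$ and a polynomial algebra on their Bocksteins $y_i,y'_i$.
Let $L$ be the lattice of integral linear forms $\ell=\sum\ell_{ij}t_{ij}$ on $r\times r$ matrices which vanish on the identity matrix $I$.
Put $\omega_\ell=\sum\ell_{ij}x_ix'_j$.
The integral Bocksteins of the $\omega_\ell$ define a map $BG\to K(L^\vee,3)$.
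Let $R$ be its homotopy fiber, and let $\alpha=x_1x'_1$.
We claim that
$$
Q_0Q_1\alpha=y_1^py'_1-y_1(y'_1)^p
$$
is nonzero in $H^{2p+2}(R)$.

The claim implies the proposition.
Indeed, on $R$ each $\omega_\ell$ is the reduction of an integral class $e_\ell$.
Let $S_r\to R$ be the torus bundle with Euler classes $pe_\ell$, where $\ell$ runs over a basis of $L$.
It is injective on mod $p$ cohomology by the Gysin sequence.
On $S_r$ the $e_\ell$ are killed by $p$, so every $\omega_\ell$ is a Bockstein.
Now take $\ell=t_{ij}-\delta_{ij}t_{11}$.

To prove the claim we use the Serre spectral sequence of $R\to BG$.
It has
$$
E_3=H^*(BG)\otimes\sym(L/p),\qquad d_3=\sum_P(\phi_P-\psi_P)\,\partial_P,
$$
where $P=(i,j)$ runs over pairs of indices, $\partial_P=\partial/\partial t_{ij}$, $\phi_P=y_ix'_j$ and $\psi_P=x_iy'_j$.
Let $G_i\cong(\ZZ/p)^2$ be the subgroup on which $x_j$ and $x'_j$ vanish for all $j\neq i$.
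Let $h_i:H^{2p+2}(BG_i)\to\FF_p$ be the coefficient of the monomial $y_i^py'_i$, and define
$$
h(z):=\sum_ih_i(z|_{G_i}),\qquad z\in H^{2p+2}(BG).
$$
Then $h(Q_0Q_1\alpha)=1$, and $h$ kills the ideal generated by $H^1(BG)$.
It suffices to show, successively for $m=1,\ldots,p$, that $h$ kills the image of
$$
d_{2m+1}:E_{2m+1}^{2p+1-2m,2m}\lra E_{2m+1}^{2p+2,0}.
$$
For $m=1$ this is clear.

\smallskip
{\em The case $2\leq m\leq p-2$.}
Let $R_i$ be the fiber of the map $BG_i\to K(\ZZ,3)$ given by the integral Bockstein of $x_ix'_i$.
Its spectral sequence has $E_3=H^*(BG_i)[t]$, with $d_3t=\theta_i:=y_ix'_i-x_iy'_i$.
There is a map $R_i\to R$ over $BG_i\to BG$ which acts on fibers by $\ell\mapsto\ell(I_i)t$, where $I_i$ is the $i$-th diagonal matrix unit.
A class of odd degree in $H^*(BG_i)$ is killed by $\theta_i$ only if it is a multiple of $\theta_i$.
Hence $E_4^{\mathrm{odd},2m}=0$ for $R_i$ in the present range, and the assertion follows by naturality.
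This also shows that $h_i$ is well defined on the page $E_{2p-1}$ for $R_i$.

\smallskip
{\em The case $m=p-1$.}
An element of the source is represented by a $d_3$-cycle
$$
\xi=\sum_P(f_P\phi_P-g_P\psi_P)+(\text{other monomials of }H^3(BG)),
$$
with coefficients in $\sym^{p-1}(L/p)$.
Its restriction to $R_i$ is a $d_3$-cycle, hence equal to $f_{ii}(I_i)t^{p-1}\theta_i$.
The number $h_i(d_{2p-1}(t^{p-1}\theta_i))$ does not depend on $i$, so it is enough to show that $\sum_if_{ii}(I_i)=0$.

The coefficient of the monomial $\phi_P\psi_Q$ in $d_3\xi$ is $\partial_Qf_P-\partial_Pg_Q$, and this must vanish for all $P$ and $Q$.
Therefore
$$
\partial_Q\partial_{P'}f_P=\partial_P\partial_{P'}g_Q=\partial_Q\partial_Pf_{P'}.
$$
So all partial derivatives of $\partial_{P'}f_P-\partial_Pf_{P'}$ vanish.
This form has degree $p-2$, so it is zero by Euler's identity.
Now put $F=\sum_Pt_Pf_P$.
Then
$$
\partial_QF=f_Q+\sum_Pt_P\partial_Pf_Q=pf_Q=0.
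$$
Thus $F$ is a linear combination of the $t_P^p$, and in particular it is additive.
Since forms of positive degree in $\sym(L/p)$ vanish at $I$, we conclude that
$$
\sum_if_{ii}(I_i)=\sum_iF(I_i)=F(I)=0.
$$

\smallskip
{\em The case $m=p$.}
Here a representing cycle has the form $\xi=\sum_a(f_ax_a+g_ax'_a)$.
The coefficients of $\phi_Px_a$ and $\psi_Px'_a$ in $d_3\xi$ show that all partial derivatives of $f_a$ and $g_a$ vanish.
Hence these forms are $p$-th powers of elements of $L/p$.
They are transgressive, because $\ell^p=P^1\ell$.
So $d_{2p+1}\xi$ is represented by an element of the ideal generated by $H^1(BG)$, which $h$ kills.
\end{pf}

\subsection{Highly connected examples}

\begin{prop}\label{connected}
Let $m\geq 2$ be even and let $d=2m+2$.
There is an $(m-1)$-connected space $T_m$, with finitely many nonzero homotopy groups, all finite $p$-groups, and a class $x\in H^d(T_m)$ of large rank with $\eta(x)\neq 0$.
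\end{prop}

\begin{pf}
Choose $r>\binom{d}{m+1}$ and consider $S=S_r\times(B\ZZ/p)^{2m}$.
Let $a_1,\ldots,a_{2m}$ be the classes of degree one coming from the last $2m$ factors.
On $S$, define
\begin{gather*}
A=a_1\cdots a_m,\qquad A'=a_{m+1}\cdots a_{2m},\qquad x=AA'\alpha,\\
u_i=Ax_i,\qquad u'_j=A'x'_j,\qquad e_{ij}=As_{ij},\qquad e'_{ij}=A's_{ij},\qquad f_{ij}=AA's_{ij}.
\end{gather*}
All these classes have degree at least $m$, and they satisfy the relations
$$
u_iu'_j-\delta_{ij}x=\beta f_{ij}-\beta A\cdot e'_{ij}-\beta A'\cdot e_{ij}.
$$
Form the product of mod $p$ Eilenberg--Mac Lane spaces having one fundamental class for each of them.
Let $T_m$ be the homotopy fiber of the map from this product to $K(\FF_p,d)^{r^2}$ given by the differences between the two sides of the relations.
Then $T_m$ has homotopy groups as stated, $x$ has large rank on $T_m$, and there is a map $S\to T_m$ pulling $x$ back to $AA'\alpha$.

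The $Q_j$ are anticommuting derivations, with $Q_ja_i=(\beta a_i)^{p^j}$ and $Q_j\beta a_i=0$.
Hence the coefficient of $\prod_{i=1}^{2m}(\beta a_i)^{p^{i+1}}$ in $Q_0\cdots Q_{2m+1}(AA'\alpha)$ is $\pm Q_0Q_1\alpha$.
This is nonzero by Proposition \ref{two}.
\end{pf}

\subsection{Bordism classes on powers}
Let $P(j)=BP/(p,v_1,\ldots,v_{j-1})$, with $P(0)=BP$, and let $\rho_j:P(j)\to H\FF_p$ be the Thom class.
We recall three standard facts \cite{BM}, \cite{JW}, \cite[V.4]{EKMM}.
The spectrum $P(j)$ has a product for which $\rho_j$ is multiplicative.
For $j\geq 1$ the map $\rho_j$ is an isomorphism on homotopy groups below degree $2p^j-2$.
Finally, the boundary map $\partial_j:P(j+1)\to\Sigma^{2p^j-1}P(j)$ satisfies $\rho_j\partial_j=Q_j\rho_{j+1}$ up to a unit.

\begin{prop}\label{bordism}
Let $T$ be a space and let $x\in H^d(T)$, with $d\geq 1$, satisfy $\eta(x)\neq 0$.
For every $N\geq 0$ there is an element of $BP_{d+2Nw(d)}(T^{N+1})$ whose mod $p$ homology class pairs nontrivially with
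$$
x\times\eta(x)\times\cdots\times\eta(x).
$$
\end{prop}

\begin{pf}
Since $2w(d)<2p^d-2$, the map $P(d)_{2w(d)}(T)\to H_{2w(d)}(T)$ is surjective.
Choose $b$ in its source with $\langle\eta(x),\rho_db\rangle=1$, and set
$$
g:=\partial_0\cdots\partial_{d-1}(b^{\times(N+1)})\in BP_*(T^{N+1}).
$$
The boundary maps lower degree by $2w(d)-d$ in total, so $g$ has the stated degree.
The $Q_j$ are primitive, so they can be moved across the Kronecker pairing at the cost of a sign.
Thus, up to a unit,
$$
\langle x\times\eta(x)^{\times N},\rho_0g\rangle=\langle Q_0\cdots Q_{d-1}(x\times\eta(x)^{\times N}),(\rho_db)^{\times(N+1)}\rangle.
$$
For $j<d$ we have $Q_j\eta(x)=0$.
The cohomology class on the right is therefore $\eta(x)^{\times(N+1)}$, and the pairing is nonzero.
\end{pf}

\section{Applications}

\subsection{Bordism classes which are not algebraic}

\begin{thm}\label{steenrod}
Let $p$ be an odd prime and let $q\geq 1$.
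For all sufficiently large $n$ there are a $q$-connected space $T$, with finitely many nonzero homotopy groups, all finite $p$-groups, and a class $\zeta\in H^{2n}(T)$ such that
\begin{enumerate}
\item $f^*\zeta=0$ for every smooth complex projective variety $X$ of dimension $n$ and every continuous map $f:X(\CC)\to T$, and
\item $\zeta$ pairs nontrivially with some element of $MU_{2n}(T)$.
\end{enumerate}
In particular, $MU_{2n}(T)$ contains an element whose mod $p$ homology class is not that of any algebraic element.
\end{thm}

\begin{pf}
Choose an even integer $m>q$, let $x\in H^d(T_m)$ be as in Proposition \ref{connected}, and put $w=w(d)$.
Write
$$
n=Nw+m+1+j,\qquad m\leq j<m+w,
$$
and assume that $n$ is so large that $\lfloor N/p^2\rfloor>2m+w$.
Set
$$
T:=K(\FF_p,2j)\times T_m^{N+1},\qquad\zeta:=\iota\times x\times\eta(x)^{\times N},
$$
where $\iota$ is the fundamental class.

Suppose that $f^*\zeta\neq 0$ on a projective variety $X$ of dimension $n$.
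The last $N$ factors of $T$ then give classes $x_1,\ldots,x_N$ of large rank on $X$ with $\eta(x_1)\cdots\eta(x_N)\neq 0$.
Theorem \ref{main} yields
$$
\lfloor N/p^2\rfloor\leq n-Nw\leq 2m+w,
$$
a contradiction.
This proves (1).

For (2), multiply the element of Proposition \ref{bordism} by a generator $S^{2j}\to K(\FF_p,2j)$.
Since $BP$ is a summand of $MU_{(p)}$, compatibly with Thom classes, clearing a denominator prime to $p$ gives the required element.
\end{pf}

\begin{re}
The factor $K(\FF_p,2j)$ serves only to reach every large dimension.
Without it, $m=2$ and $N=4p^2$ give a simply connected example with $n=4p^2w(6)+3$.
We have not tried to make the dimension small.
\end{re}

\subsection{Manifolds which are projective away from $p$}
The obstruction can be concentrated in a manifold which is invisible away from $p$.

\begin{thm}\label{sphere}
Let $p$ be an odd prime.
For all sufficiently large $n$ there is a closed, simply connected, stably complex $2n$-manifold $\Sigma$, with the $\ZZ[1/p]$-homology of $S^{2n}$, such that every continuous map to $\Sigma$ from a smooth complex projective variety of dimension $n$ has degree divisible by $p$.
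\end{thm}

\begin{pf}
Take $T$ and $\zeta$ from Theorem \ref{steenrod}, with $q=1$.
It suffices to find such a homology sphere with a map to $T$ on which $\zeta$ is nonzero.

As $p$ is odd, $MSU_{(p)}$ has homotopy only in even degrees \cite{Stong}, so it receives a ring map from $MU$.
Hence $\zeta$ pairs nontrivially with an element of the reduced group $\widetilde{MSU}_{2n}(T)$.
Let $F_e$ be the fiber of multiplication by $p^e$ on $BSU$.
It is simply connected, and its homotopy groups are finite $p$-groups.
The colimit of the $F_e$ is the fiber of $BSU\to BSU[1/p]$, so it maps to $BSU$ by a mod $p$ homology equivalence.
The induced map of Thom spectra becomes an equivalence after smashing with $T$, since the reduced homology groups of $T$ are finite $p$-groups.
Our element is therefore represented, for some $e$, by a closed manifold $M$ with a map
$$
f:M\lra F_e\times T
$$
whose first component lifts the stable normal bundle.
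The signature of $M$ is zero, as its Pontryagin classes are torsion.

By surgery below the middle dimension \cite[Theorem 1.2]{Wall}, we may assume that $f$ is $n$-connected.
Then $M$ is simply connected, and by Poincar\'e duality $H_i(M;\ZZ[1/p])$ vanishes for $i\neq 0,n,2n$ and is free for $i=n$.
The map $\pi_{n+1}(f)\to H_n(M;\ZZ)$ has kernel and cokernel finite $p$-groups.
Each element of $\pi_{n+1}(f)$ determines a framed immersed $n$-sphere in $M$.
For $n$ even, its self-intersection number is determined by the intersection form.
For $n$ odd, the self-intersection numbers define a quadratic refinement of the intersection form on $H_n(M;\ZZ/2)$.

Replace $M$ by $M\# M$.
This doubles the value of $\zeta$, and makes the Arf invariant zero when $n$ is odd.
In either parity, $H_n(M;\ZZ)$ modulo torsion now has a Lagrangian summand on which the self-intersection numbers vanish.
After multiplication by a power of $p$, a basis of this summand is represented by framed immersed spheres, which the Whitney trick makes embedded and disjoint.
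Surgery on them preserves the bordism class over $F_e\times T$ and simple connectivity.
Since they form a basis of a Lagrangian over $\ZZ[1/p]$, the resulting manifold $\Sigma$ is a $\ZZ[1/p]$-homology sphere.
\end{pf}

\begin{cor}\label{exotic}
Let $p$ and $n$ be as in Theorem \ref{sphere}, and let $Y$ be any simply connected smooth projective variety of dimension $n$, for example $\CC\PP^n$.
There is a closed, simply connected, almost complex manifold $M$ such that
\begin{enumerate}
\item there is a map $M\to Y(\CC)$ which is a homotopy equivalence after inverting $p$,
\item every continuous map to $M$ from a smooth projective variety of dimension $n$ has degree divisible by $p$, and
\item $H^*(M;\FF_p)$ is not isomorphic, as an algebra over the Steenrod algebra, to the cohomology of any smooth projective variety.
\end{enumerate}
\end{cor}

\begin{pf}
Let $M=Y(\CC)\#\Sigma$.
The Chern classes of $\Sigma$ are torsion and its Euler characteristic is $2$.
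Hence the top Chern number of the stably complex manifold $M$ equals its Euler characteristic, and $M$ is almost complex \cite{Thomas}.
The collapse maps to $Y(\CC)$ and to $\Sigma$ give (1) and (2).
For (3), the classes pulled back along $M\to\Sigma\to T$ violate the inequality of Theorem \ref{main}, which involves only the structure in question.
\end{pf}

\end{document}
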